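\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,mathrsfs,enumerate,a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
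\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bP}{\mathbf P}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\begin{document}

\title[Reaction-diffusion equations with scaling-critical noise]{Well-posedness and anomalous renormalization for reaction-diffusion equations driven by scaling-critical noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{stochastic reaction-diffusion equations, non-trace-class noise, critical SPDE, renormalization, anomalous exponents, Hardy potential, blow-up criteria, global well-posedness}
\subjclass[2020]{Primary 60H15; Secondary 35K57, 35R60, 60H17}

\begin{abstract}
We construct solutions to reaction-diffusion systems on $\T^d$, $d\geq3$, driven by multiplicative noise which is white in time and has spatial covariance of order $|x|^{-2}$. This is the borderline excluded by Dalang's condition and by the subcriticality assumption for singular SPDEs: the noise scales like the Laplacian, and solutions have to be sought among distributions. For arbitrary polynomial reactions and fluxes, and affine noise coefficients of small but fixed size, we prove local existence, pathwise uniqueness, a blow-up criterion, and convergence of renormalized smooth approximations. The renormalization is not of Wick type. For the noise used in population dynamics, each rate constant is multiplied by a power of the mollification scale whose exponent depends on the strength of the noise. Solutions are global for the Allen--Cahn, Fisher--KPP, Lotka--Volterra and Gray--Scott models. For the Fisher--KPP equation we also show that the approximations tend to zero if the renormalization is omitted, if the noise is too strong, or if its covariance is a more singular power.
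\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In chemistry and ecology, a fluctuating environment is commonly modeled by adding multiplicative noise to a system of reaction-diffusion equations. This leads to SPDEs of the form
\begin{equation}\label{eq:formal}
\dd u_i-\nu_i\Delta u_i\,\dd t=\big[\dv F_i(u)+f_i(u)\big]\dd t+\sum_{j=1}^\ell g_i^j(u)\,\dd W^j,\qquad u_i(0)=u_{0,i},
\end{equation}
for $i\in\{1,\dots,\ell\}$. A basic question is how rough in space the noises $W^j$ may be.

Agresti, Germ and Veraar \cite{AGV} recently developed a local theory for \eqref{eq:formal} with non-trace-class noise and critical initial data. They measure roughness by a summability exponent $\zeta\geq 2$ of the noise intensities, and require
\begin{equation}\label{eq:dalang}
\lambda:=1-\frac d2+\frac d\zeta>0,\qquad\text{that is,}\qquad \zeta<\frac{2d}{d-2}\quad\text{if }d\geq2.
\end{equation}
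For homogeneous noise this is essentially Dalang's condition \cite{Dal}. It makes solutions H\"older continuous of every order below $\lambda$, so that $f(u)$ and $F(u)$ are defined pointwise. The global results in \cite{AV24,Cer,MS} also concern function-valued solutions. Regularity structures \cite{Hai} and paracontrolled calculus \cite{GIP} do not remove the restriction, because for non-constant $g$ their subcriticality assumption is again $\lambda>0$.

In this paper we give a solution theory at $\lambda=0$ for $d\geq3$. There the noise term is not a lower order perturbation at any scale, and the solution is not locally Gaussian. Polynomials of $u$ therefore cannot be defined through Wick powers of a Gaussian field, as in the additive case \cite{DPD}. We show that they have a canonical meaning nevertheless, that the resulting equation is well-posed, and that it is the limit of equations with smooth noise.

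The closest earlier work is that of Mueller and Tribe \cite{MT}. They solved the \emph{linear} scalar equation on $\R^d$ with covariance $|x|^{-2}$ and weak coupling, and showed that the solution is a singular measure. The exponent in \eqref{eq:a} below appears in their second moment bounds. The two-dimensional counterpart of their process is the critical stochastic heat flow \cite{CSZ}, which is linear as well. Nonlinear noise coefficients at $\lambda=0$ were studied in \cite{DG,DHL}, without reaction terms and with a noise strength that tends to zero logarithmically. Here the noise strength stays fixed. To our knowledge, nonlinear reaction or flux terms have not been treated in this regime before.

\subsection{Scaling and criticality of the noise}
The following computation is only a guide and is not used in the proofs. If $W$ has spatial covariance $|x|^{-2}$ on $\R^d$, then $\partial_tW(L^2t,Lx)$ has the law of $L^{-2}\partial_tW(t,x)$. The constant $\gamma$ in $\dd u=\Delta u\,\dd t+\gamma u\,\dd W$ is thus invariant under parabolic scaling. For constant initial data, the function $M(t,x)=\E[u(t,0)u(t,x)]$ solves
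\[
\partial_tM=2\Delta M+\gamma^2|x|^{-2}M.
\]
By \cite{BG}, positive solutions are at least as singular as $|x|^{-a}$ at the origin, where
\begin{equation}\label{eq:a}
a=\frac{d-2}2-\sqrt{\frac{(d-2)^2}4-\frac{\gamma^2}2}.
\end{equation}
If the noise is mollified at scale $\e$, one therefore expects $\e^au^2$, rather than $u^2$, to converge. Similarly, a monomial of degree $N$ should carry an exponent determined by an $N$-particle Schr\"odinger operator with inverse-square interactions. This is the mechanism behind anomalous scaling in the Kraichnan model \cite{GK}. The difficulty is that the moment equations are no longer closed once a reaction term is present.

\subsection{Illustration: the Fisher--KPP equation}
Let $W$ be a noise on $\T^d$ whose covariance equals $|x|^{-2}$ up to a smooth function, and let $W_\e=\varrho_\e*W$ be its spatial mollification (see Assumption \ref{ass:noise}). For a continuous $u_0\geq0$ with $u_0\not\equiv0$, and constants $c_\e\geq0$, consider
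\begin{equation}\label{eq:KPP}
\dd u^\e-\Delta u^\e\,\dd t=\big(u^\e-c_\e(u^\e)^2\big)\dd t+\gamma u^\e\,\dd W_\e,\qquad u^\e(0)=\varrho_\e*u_0.
\end{equation}
The next statement is a special case of the results in Section \ref{s:main}.

\begin{theorem}\label{t:intro}
Let $d\geq3$, let $\gamma>0$ be small, and let $a$ be given by \eqref{eq:a}. There is a constant $c_\varrho>0$ such that, for $c_\e=c_\varrho\e^a$, the solutions $u^\e$ converge in probability, locally uniformly in $t\geq0$, to a measure-valued process $u$ which does not depend on $\varrho$. It is the pathwise unique solution of
\[
\dd u-\Delta u\,\dd t=\big(u-[u^2]\big)\dd t+\gamma u\,\dd W,\qquad u(0)=u_0,\qquad [u^2]:=\lim_{r\downarrow0}r^a\big(e^{r^2\Delta}u\big)^2 .
\]
Almost surely, for every $T>0$, $[u^2]$ is non-zero on $(0,T)$ and $u\notin L^2((0,T)\times\T^d)$. If instead $c_\e=1$, then $u^\e\to0$ in $L^1(\Omega\times(0,T)\times\T^d)$.
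\end{theorem}

The general results cover systems with different diffusivities, sign-changing solutions, and any combination of additive and linear multiplicative noise. They include:
\begin{itemize}
\item Renormalized polynomials and their exponents -- Theorem \ref{t:products}.
\item Local well-posedness and a blow-up criterion -- Theorem \ref{t:local}.
\item Convergence of smooth approximations -- Theorem \ref{t:conv}.
\item Positivity and global well-posedness for triangular systems -- Theorem \ref{t:global}.
\item Necessity of renormalization, of weak coupling, and of $\lambda\geq0$ -- Proposition \ref{p:sharp}.
\end{itemize}

The proofs rest on a Tanaka-type formula. We test the tensor power $u^{\otimes N}$ against the heat kernel of the $N$-particle operator. The critical It\^o correction then cancels exactly, and all remaining terms are subcritical. This expresses the polynomials of $u$ through a Volterra equation, which we solve together with the equation for $u$ by contraction. Formulas of this kind were used for collision local times of superprocesses in \cite{BEP,EP}.

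Section \ref{s:main} contains the main results and Section \ref{s:appl} the applications. All proofs are collected in Section \ref{s:proofs}.

\section{Main results}\label{s:main}

\subsection{Setting}
Throughout, $d\geq3$, $\T^d=\R^d/\mathbb Z^d$, and $\ell\geq1$, $N\geq2$ are integers. We put
\[
\delta:=\frac1{64N}.
\]

\subsubsection{Function spaces}
Let $P_\theta=e^{\theta\Delta}$ be the heat semigroup on $\T^d$, with kernel $p_\theta$. For vectors we write $(\bP_\theta u)_i=P_{\nu_i\theta}u_i$. By $\cC^\alpha$ we denote the closure of the smooth functions in $B^\alpha_{\infty,\infty}(\T^d)$, with values in a finite-dimensional space which is clear from the context. For $\alpha>0$ we use on $\cC^{-\alpha}$ the equivalent norm
\[
\|w\|_{-\alpha}=\sup_{0<\theta\leq1}\theta^{\alpha/2}\|P_\theta w\|_{L^\infty}.
\]
Standard facts on Besov spaces and the Littlewood--Paley blocks $\Delta_n$ can be found in \cite[Chapter 2]{BCD}.

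\subsubsection{Nonlinearities and coefficients}
Let $\cP$ be the space of polynomials of degree at most $N$ in $y\in\R^\ell$.

\begin{assumption}\label{ass:coeff}
We have $\nu_i>0$, $f_i\in\cP$ and $F_i\in\cP^d$. The functions $g_i^j:\R^\ell\to\R$ are affine, and $u_0\in\cC^{-\delta}$ is deterministic. We set
\[
\kappa:=\max_{i,j}\big(|g_i^j(0)|^2+|\nabla g_i^j|^2\big).
\]
\end{assumption}

We call the noise coefficient \emph{diagonal} if $g_i^j(y)=\gamma_i^jy_i$ for constants $\gamma_i^j\in\R$.

\subsubsection{The noise term}

\begin{assumption}\label{ass:noise}
The function $k\in L^1(\T^d)$ is even, positive definite and smooth away from $0$, and $k(x)-|x|^{-2}$ extends smoothly across $0$. The noises $W^1,\dots,W^\ell$ are independent Wiener processes on a filtered probability space satisfying the usual conditions, with
\[
\E\lb W^j(t),\varphi\rb^2=t\|\varphi\|_H^2,\qquad \|\varphi\|_H^2:=\sum_{n\in\mathbb Z^d}\hat k(n)|\hat\varphi(n)|^2 .
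\]
The mollifier $\varrho$ is a smooth probability density supported in the unit ball, with $\|\varrho\|_{C^1}\leq M_0$.
\end{assumption}

The periodic Riesz kernel is an example. One always has $\hat k(n)\eqsim|n|^{2-d}$ for large $|n|$. The intensities $\hat k(n)^{1/2}$ are therefore in $\ell^\zeta$ if and only if $\zeta>\frac{2d}{d-2}$, so \eqref{eq:dalang} fails.

For $0<\e\leq\frac1{16}$ let $\varrho_\e=\e^{-d}\varrho(\cdot/\e)$, $W^j_\e=\varrho_\e*W^j$ and $u_0^\e=\varrho_\e*u_0$. The covariance of $W_\e^j$ is $k_\e=k*\varrho_\e*\varrho_\e(-\,\cdot)$. The value $\e=0$ refers to the unmollified objects. Both assumptions are in force from now on.

\subsection{Renormalized polynomials}
For a linear map $\fa$ and $r>0$ we write $r^\fa=\exp(\fa\log r)$.

\begin{theorem}[Renormalized polynomials]\label{t:products}
There exists $\kappa_0=\kappa_0(d,\ell,N,\nu,k,M_0)>0$ such that for $\kappa\leq\kappa_0$ there is a linear map $\fa:\cP\to\cP$, depending only on $d,N,\nu$ and $g$, with the following properties.
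\begin{enumerate}[\rm(1)]
\item $\fa$ vanishes on affine functions, and
\begin{equation}\label{eq:expansion}
\fa=\frac1{2(d-2)}\sum_{i,i',j=1}^\ell\frac{g_i^j(y)g_{i'}^j(y)}{\nu_i+\nu_{i'}}\,\partial_{y_i}\partial_{y_{i'}}+O(\kappa^2).
\end{equation}
\item If $g$ is diagonal, then every monomial is an eigenvector, $\fa y^\bn=a_\bn y^\bn$. The exponent of $y_iy_{i'}$ is
\begin{equation}\label{eq:pair}
\frac{d-2}2-\sqrt{\frac{(d-2)^2}4-\frac{\sum_j\gamma_i^j\gamma_{i'}^j}{\nu_i+\nu_{i'}}}\,.
\end{equation}
\item Let $\tau$ be a bounded stopping time. Let $u$ and $b$ be progressively measurable, with paths in $C([0,\tau];\cC^{-3\delta})$ and $L^8(0,\tau;\cC^{-5/4})$, and suppose that, in the sense of distributions on $[0,\tau]$,
\begin{equation}\label{eq:linear}
\dd u_i-\nu_i\Delta u_i\,\dd t=b_i\,\dd t+\sum_jg_i^j(u)\,\dd W^j,\qquad u(0)=u_0 .
\end{equation}
Then for every $Q\in\cP$ the limit
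\begin{equation}\label{eq:product}
[Q](u):=\lim_{r\downarrow0}\,(r^\fa Q)(\bP_{r^2}u)
\end{equation}
exists in probability in $L^8(0,\tau;\cC^{-1/4})$.
\end{enumerate}
\end{theorem}

The stochastic integral in \eqref{eq:linear} is an ordinary It\^o integral, because $\|\varphi w\|_H\lesssim_\varphi\|w\|_{-3\delta}$ for smooth $\varphi$. In the rest of this section, except in Subsection \ref{ss:sharp}, we assume $\kappa\leq\kappa_0$.

\begin{remark}
For constant $g$ the leading term in \eqref{eq:expansion} is nilpotent. Its exponential is Wick ordering with a logarithmically divergent variance. For diagonal $g$ the same formula produces powers of $r$ instead. Only the linear part of $g$ has to be small, since $g(0)$ can be made small by dividing $u$ by a constant.
\end{remark}

\subsection{Local existence, uniqueness, and blow-up criterion}
We interpret \eqref{eq:formal} as
\begin{equation}\label{eq:main}
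\dd u_i-\nu_i\Delta u_i\,\dd t=\big(\dv[F_i](u)+[f_i](u)\big)\dd t+\sum_jg_i^j(u)\,\dd W^j,\qquad u(0)=u_0 .
\end{equation}

\begin{definition}
A pair $(u,\sigma)$ is a \emph{local solution} to \eqref{eq:main} if $\sigma$ is the increasing limit of bounded stopping times $\sigma_n<\sigma$, the process $u$ is adapted with paths in $C([0,\sigma);\cC^{-3\delta})$, and on each $[0,\sigma_n]$ the limits \eqref{eq:product} exist and \eqref{eq:main} holds in the sense of distributions. It is \emph{global} if $\sigma=\infty$ a.s.
\end{definition}

\begin{theorem}[Local existence and uniqueness]\label{t:local}
There is a local solution $(u,\sigma)$ to \eqref{eq:main} with $\sigma>0$ a.s.\ and the following properties.
\begin{enumerate}[\rm(1)]
\item \emph{(Uniqueness and maximality)} Every local solution $(v,\sigma')$ satisfies a.s.\ $\sigma'\leq\sigma$ and $v=u$ on $[0,\sigma')$.
\item \emph{(Blow-up criterion)} $\P\big(\sigma<\infty,\ \sup_{t<\sigma}\|u(t)\|_{-3\delta}<\infty\big)=0$.
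\item \emph{(Non-triviality)} There is an invertible map $Z_*=I+O(\kappa)$ on $\cP$ such that, for continuous $u_0$ and all $Q\in\cP$,
\[
\lim_{t\downarrow0}\frac1t\int_0^t[s^{-\fa/2}Q](u)(s)\,\dd s=(Z_*Q)(u_0)\qquad\text{in probability in }\cC^{-1/4}.
\]
\end{enumerate}
\end{theorem}

We refer to $(u,\sigma)$ as the maximal solution. No smallness is required of $f$, $F$ or $u_0$.

\subsection{Convergence of smooth approximations}

\begin{theorem}[Convergence]\label{t:conv}
There is an invertible map $Z_\varrho=I+O(\kappa)$ on $\cP$, which fixes affine functions, with the following property. Put $Q^\e:=Z_\varrho\e^\fa Q$ for $Q\in\cP$. Let $(u^\e,\sigma^\e)$ be the maximal continuous mild solution of
\begin{equation}\label{eq:approx}
\dd u^\e_i-\nu_i\Delta u^\e_i\,\dd t=\big(\dv F^\e_i(u^\e)+f^\e_i(u^\e)\big)\dd t+\sum_jg_i^j(u^\e)\,\dd W_\e^j,\qquad u^\e(0)=u_0^\e .
\end{equation}
Then for every bounded stopping time $\tau<\sigma$ and all $Q\in\cP$ we have, as $\e\downarrow0$, $\P(\sigma^\e>\tau)\to1$ and
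\[
\sup_{t\leq\tau}\|u^\e(t)-u(t)\|_{-3\delta}+\|Q^\e(u^\e)-[Q](u)\|_{L^8(0,\tau;\cC^{-1/4})}\to0\qquad\text{in probability.}
\]
If $g$ is diagonal, then $Z_\varrho$ and $Z_*$ multiply each monomial by a positive constant.
\end{theorem}

The noise in \eqref{eq:approx} is smooth in space, so that $(u^\e,\sigma^\e)$ exists by the usual fixed point argument, and $u^\e$ is unbounded on $[0,\sigma^\e)$ if $\sigma^\e<\infty$. For diagonal $g$ the renormalized equation describes the same reaction network, with the rate constant of $y^\bn$ multiplied by a constant times $\e^{a_\bn}$. The exponent may have either sign, by \eqref{eq:pair}.

\subsection{Positivity and global well-posedness}
Write $f_i=\sum_\bn f_{i,\bn}y^\bn$.

\begin{theorem}[Triangular systems]\label{t:global}
Let $g$ be diagonal, $F=0$ and $u_{0,i}\geq0$. Suppose that $f_{i,\bn}\geq0$ whenever $y^\bn$ does not contain $y_i$. Then $u_i$ and $[y^\bn](u)$ are non-negative measures. Suppose in addition that there is a lower triangular matrix $A$, with $A_{ii}=1$ and $A_{ii'}\geq0$, such that
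\begin{equation}\label{eq:triangular}
\sum_{i'\leq i}A_{ii'}f_{i',\bn}\leq0\qquad\text{for all $i$ and all }|\bn|\geq2 .
\end{equation}
Then the maximal solution is global.
\end{theorem}

Condition \eqref{eq:triangular} is the triangular structure of the deterministic theory \cite{Pie}, imposed on each reaction separately. Function-valued solutions of triangular systems with non-trace-class noise were treated in \cite{MS}.

\subsection{Sharpness}\label{ss:sharp}

\begin{proposition}\label{p:sharp}
Let $u^\e$ solve \eqref{eq:KPP}, with a bounded $u_0\geq0$ and $\gamma>0$ not necessarily small.
\begin{enumerate}[\rm(1)]
\item If $c_\e=1$, then $u^\e\to0$ in $L^1(\Omega\times(0,T)\times\T^d)$ for every $T$.
\item If $\gamma$ is large enough, then $\|u^\e(t)\|_{L^1}\to0$ in probability for all $t>0$, for any choice of $c_\e\geq0$.
\item The conclusion of {\rm(2)} holds for every $\gamma>0$ if $k$ is replaced by a covariance with $k(x)\eqsim|x|^{-\beta}$ near $0$, where $2<\beta<d$.
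\end{enumerate}
\end{proposition}

Part (1) is an analogue for multiplicative noise of the triviality result in \cite{HRW}. Parts (2) and (3) follow from the fractional moment method for directed polymers \cite{CV,Lac}.

\begin{remark}
We do not determine the optimal $\kappa_0$. We also do not treat non-affine $g$, boundary conditions, or space-time white noise in $d=2$, where Hardy's inequality fails.
\end{remark}

\section{Applications}\label{s:appl}

We revisit the models of \cite[Section 3]{AGV}, with diagonal $g$ and $\kappa\leq\kappa_0$. We write $[u^2]$ for $[y^2](u)$, and similarly for other monomials.

\subsection{Allen--Cahn type nonlinearities: cubic $f$}

\begin{example}[Allen--Cahn equation]
For every $u_0\in L^\infty(\T^d)$, of any sign, the equation
\[
\dd u-\Delta u\,\dd t=(u-[u^3])\,\dd t+\gamma u\,\dd W
\]
has a unique global solution. Indeed, let $Y$ and $Y^\e$ solve the equations without the cubic term, with datum $|u_0|$. Theorem \ref{t:global} shows that $Y$ is global. The comparison principle for smooth noise (see Subsection \ref{ss:global}) gives $|u^\e|\leq Y^\e$. Hence $-Y\leq u\leq Y$ by Theorem \ref{t:conv}, and Theorem \ref{t:local}(2) applies. The exponent of $u^3$ is $\frac{3\gamma^2}{2(d-2)}+O(\gamma^4)$.
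\end{example}

\begin{example}[Gray--Scott model]
Let $f_1=-y_1y_2^2+r_1(1-y_1)$ and $f_2=y_1y_2^2-r_2y_2$ with $r_1,r_2\geq0$. Then \eqref{eq:triangular} holds with $A_{21}=1$. The system is therefore globally well-posed for non-negative data, for all $\nu_1,\nu_2>0$ and all $d\geq3$.
\end{example}

\subsection{Fisher--KPP type nonlinearities: quadratic $f$}

\begin{proof}[Proof of Theorem \ref{t:intro}]
Existence, uniqueness and convergence follow from Theorems \ref{t:local}, \ref{t:conv} and \ref{t:global}, and \eqref{eq:a} is a case of \eqref{eq:pair}. By Theorem \ref{t:local}(3), a.s.\ $[u^2]\neq0$ on every $(0,T)$. On the event $u\in L^2((0,T)\times\T^d)$ we would have $r^a(P_{r^2}u)^2\to0$ in $L^1$, because $a>0$. This event is thus null. The last assertion is Proposition \ref{p:sharp}(1).
\end{proof}

\begin{example}[Predator-prey system]
For $f_1=y_1-y_1y_2$ and $f_2=-y_2+y_1y_2$, Theorem \ref{t:global} again applies with $A_{21}=1$. Global well-posedness of this model with non-trace-class noise is raised as a problem in \cite{AGV}. On the torus, with constant diffusivities and diagonal $g$, we obtain it for a noise rougher than those admitted there.

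By \eqref{eq:pair}, the exponent of $y_1y_2$ has the sign of $\sum_j\gamma_1^j\gamma_2^j$. The predation rate in \eqref{eq:approx} thus tends to zero if the two environments are positively correlated, and to infinity if they are negatively correlated.
\end{example}

\subsection{Burgers type nonlinearities: quadratic $F$}

\begin{example}
For $e\in\R^d$, the equation $\dd u-\Delta u\,\dd t=e\cdot\nabla[u^2]\,\dd t+\gamma u\,\dd W$ is locally well-posed. It is the limit of the mollified equations with flux $c_\varrho\e^a(u^\e)^2e$, with $a$ as in \eqref{eq:a}. We do not know whether its solutions are global.
\end{example}

\section{Proofs of the main results}\label{s:proofs}

We fix the moment $m:=4d/\delta$. The constant $\kappa_0$ will be decreased finitely many times, in a way that depends only on $d,\ell,N,\nu,k,M_0$.

We append to $u$ a component $u_{\ell+1}\equiv1$, with $\nu_{\ell+1}=\nu_1$ and with zero drift and noise. Then $g^j(u)=\Gamma^ju$ for matrices with $|\Gamma^j|^2\lesssim\kappa$. We identify $\cP$ with the symmetric tensors in $E:=(\R^{\ell+1})^{\otimes N}$ through $Q(y)=\lb Q,(y,1)^{\otimes N}\rb$.

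\subsection{The linear equation}
The noise term is critical, so its estimate must not lose any regularity. We therefore take moments before suprema. For $T<\infty$ and $\Lambda\geq1$ put
\begin{gather*}
\tn w_\alpha=\max_i\sup_{0<\theta\leq1,\ x\in\T^d}\theta^{\alpha/2}\|P_\theta w_i(x)\|_{L^m(\Omega)},\\
\|w\|_{\cX_\alpha}=\sup_{t\leq T}e^{-\Lambda t}\tn{w(t)}_\alpha,\qquad
\|b\|_{\cY_\alpha}=\|e^{-\Lambda t}b\|_{L^m(\Omega;L^8(0,T;\cC^{-\alpha}))}.
\end{gather*}
The spaces $\cX_\alpha$ and $\cY_\alpha$ consist of progressively measurable processes. We have $\|\Delta_nw(x)\|_{L^m(\Omega)}\lesssim2^{n\alpha}\tn w_\alpha$ and $d/m<\delta$. Integrating in $x$ and using Bernstein's inequality, we get
\begin{equation}\label{eq:embed}
\|w\|_{L^m(\Omega;\cC^{-\alpha-\delta})}\lesssim\tn w_\alpha .
\end{equation}
We write $o_\Lambda$ for constants which tend to $0$ as $\Lambda\to\infty$, uniformly in $\e$. Define
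\[
\cS^\e w(t)=\sum_j\int_0^t\bP_{t-s}\big(\Gamma^jw(s)\,\dd W^j_\e(s)\big),\qquad \bP*b(t)=\int_0^t\bP_{t-s}b(s)\,\dd s .
\]

\begin{lemma}\label{l:linear}
If $\kappa_0$ is small, the following holds for all $\e\in[0,\frac1{16}]$, with constants independent of $\e$.
\begin{enumerate}[\rm(1)]
\item $\|\cS^\e w\|_{\cX_\alpha}\leq\frac14\|w\|_{\cX_\alpha}$ for $\alpha\in\{\delta,2\delta,3\delta\}$, and $\|\cS^\e w-\cS^0w\|_{\cX_{2\delta}}\lesssim\e^\delta\|w\|_{\cX_\delta}$.
\item $\tn{\cS^\e w(t)-\cS^\e w(s)}_{2\delta}\lesssim_{T,\Lambda}|t-s|^{\delta/2}\|w\|_{\cX_\delta}$.
\item $\|\bP*b\|_{\cX_\alpha}\leq o_\Lambda\|b\|_{\cY_{5/4}}$.
\item Let $\|b\|_{L^8(0,T;\cC^{-5/4})}\leq R$ a.s. Then the equation $u=\bP u_0^\e+\bP*b+\cS^\e u$ has a solution which is bounded in $\cX_\delta$ and in $C^{\delta/2}([0,T];L^m(\Omega;\cC^{-3\delta}))$, and has continuous paths in $\cC^{-3\delta}$. Any solution $v$ on a stochastic interval $[0,\tau]$ with $\one_{[0,\tau]}v\in\cX_{3\delta}$ agrees with it there.
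\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\beta\in\{0,\delta\}$ let
\[
\|\varphi\|_{H_\beta}^2:=\sum_n(1+|n|)^{2-d+2\beta}|\hat\varphi(n)|^2\eqsim\int_0^1\vartheta^{\frac{d-2}2-\beta}\|P_\vartheta\varphi\|_{L^2}^2\frac{\dd\vartheta}\vartheta .
\]
By completing the square in the product of two Gaussians, $P_\vartheta(p_\theta(x-\cdot)w)(x')$ equals $p_{\theta+\vartheta}(x-x')$ times a deterministic convex combination of values of $P_{\theta\vartheta/(\theta+\vartheta)}w$. Since $\alpha+\beta<\frac12\leq\frac{d-2}2$, Minkowski's inequality gives
\begin{align*}
\big\|\|p_\theta(x-\cdot)w\|_{H_\beta}\big\|^2_{L^m(\Omega)}
&\lesssim\tn w_\alpha^2\int_0^1\vartheta^{\frac{d-2}2-\beta}\big((\theta+\vartheta)\wedge1\big)^{-\frac d2}(\theta\wedge\vartheta)^{-\alpha}\frac{\dd\vartheta}\vartheta\\
&\lesssim\tn w_\alpha^2\,(\theta\wedge1)^{-1-\alpha-\beta}.
\end{align*}
We use this with $\beta=0$, together with $|\hat\varrho|\leq1$ and the Burkholder--Davis--Gundy inequality. For $\theta\leq1$ we obtain
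\[
e^{-2\Lambda t}\|P_\theta(\cS^\e w)_i(t,x)\|_{L^m(\Omega)}^2\lesssim\kappa\|w\|_{\cX_\alpha}^2\int_0^\infty e^{-2s}\big((\theta+\nu_is)\wedge1\big)^{-1-\alpha}\dd s\lesssim\kappa\,\theta^{-\alpha}\|w\|^2_{\cX_\alpha}.
\]
The constant does not depend on $T$ or $\Lambda$, which proves the first claim. For the second, take $\alpha=\beta=\delta$ and use $|\hat\varrho(\e n)-1|\lesssim(\e|n|)^\delta$.

(2) Put $h=t-s$. The increment is $(\bP_h-1)\cS^\e w(s)$ plus the stochastic integral over $[s,t]$. After applying $P_\theta$, both have $L^m(\Omega)$-norm
\[
\lesssim\theta^{-\delta/2}(1\wedge h/\theta)^{1/2}\|w\|_{\cX_\delta}\leq\theta^{-\delta}h^{\delta/2}\|w\|_{\cX_\delta}.
\]

(3) Use $\|\bP_tb\|_{L^\infty}\lesssim_Tt^{-5/8}\|b\|_{-5/4}$ and H\"older's inequality, noting that $\frac58\cdot\frac87<1$.

(4) Existence in $\cX_\delta$ follows from (1) and (3). The increments of $\bP u_0^\e+\bP*b$ are split as in (2), and the integral over $[s,t]$ is $O(|t-s|^{1/4})$ in $L^\infty$. Now apply \eqref{eq:embed} and Kolmogorov's criterion. Finally, $w=\one_{[0,\tau]}(u-v)$ satisfies $w=\one_{[0,\tau]}\cS^\e w$, so $w=0$ by (1).
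\end{proof}

As usual, the mild equation in (4) is equivalent to \eqref{eq:linear} with data $(u_0^\e,W_\e)$. If $\e>0$, the noise is smooth and $\bP*b$ is bounded and continuous, so that $u$ has paths in $C([0,T]\times\T^d)$.

\subsection{Heat kernels of the $N$-particle operator}\label{ss:kernels}
This subsection is deterministic. We consider functions of $z=(z_1,\dots,z_N)\in\R^{Nd}$ with values in $E$ or, column by column, in $\mathrm{End}(E)$. Let $D$ act on the component $(i_1,\dots,i_N)$ as $\sum_p\nu_{i_p}\Delta_{z_p}$. Let the diagonal matrix $G(z)$ be its heat kernel at time $1$. We write $h_{[\theta]}(z)=\theta^{-Nd/2}h(z/\sqrt\theta)$.

Let $\Gamma_p^j$ denote the action of $\Gamma^j$ on the $p$-th factor of $E$, and put
\[
V[k](z)=\sum_{p<p'}k(z_p-z_{p'})\sum_j(\Gamma_p^j\Gamma_{p'}^j)^{\top},\qquad U(z)=\sum_{p<p'}|z_p-z_{p'}|^{-2}.
\]
Let $V_0=V[|\cdot|^{-2}]$, and $V_\eta=V[|\cdot|^{-2}*\varrho_\eta*\varrho_\eta(-\,\cdot)]$ for $\eta>0$. Then
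\begin{equation}\label{eq:Vbounds}
|V_\eta|+|\eta\partial_\eta V_\eta|\lesssim\kappa\,(U\wedge\eta^{-2}),\qquad|V_\eta-V_0|\lesssim\kappa\,U\,(1\wedge\eta U^{1/2}).
\end{equation}

\begin{proposition}\label{p:kernels}
If $\kappa_0$ is small, there are matrices $\fa,Z_\varrho,Z_*\in\mathrm{End}(E)$ which preserve $\cP$ and have the algebraic properties stated in Theorems {\rm\ref{t:products}(1)--(2)}, {\rm\ref{t:local}(3)} and {\rm\ref{t:conv}}. Moreover, there are $\mathrm{End}(E)$-valued kernels $K^\e$, $0\leq\e\leq\frac1{16}$, and $\wt K^r$, $0<r\leq1$, in $C((0,\infty);L^1(\R^{Nd}))$ such that:
\begin{enumerate}[\rm(1)]
\item For $\e>0$, $\partial_\theta K^\e=(D+V_\e)K^\e$, and $K^\e_\theta-G_{[\theta]}Z_\varrho\e^\fa\to0$ in $L^1$ as $\theta\downarrow0$.
\item $\partial_\theta\wt K^r=(D+V_0)\wt K^r$, $\wt K^r\in C([0,\infty);H^1)$, and $\wt K^r_0=G_{[r^2]}r^\fa$.
\item $K^0_\theta=\Phi_{[\theta]}Z_*\theta^{\fa/2}$ with $\Phi\in L^1$ and $\int\Phi=I$. Furthermore, $|\theta^{\pm\fa/2}|\lesssim\theta^{-1/64}$ for $\theta\leq1$.
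\item Let $\alpha\in(0,2)$. Uniformly in $\e$ and $r$,
\begin{equation}\label{eq:Kbound}
\|K^\e_\theta\|_{B^\alpha_{1,\infty}}+\|\wt K^r_\theta\|_{B^\alpha_{1,\infty}}\lesssim_{\alpha,T}\theta^{-\frac\alpha2-\frac1{64}},\qquad0<\theta\leq T.
\end{equation}
For each $\theta>0$, both $K^\e_\theta$ and $\wt K_\theta^r$ converge to $K^0_\theta$ in $B^\alpha_{1,\infty}$ as $\e,r\downarrow0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use self-similar variables, as was done for a single inverse-square potential in \cite{VZ}. With $s=\log(\theta/\e^2)$, the function $h(s)_{[\theta]}$ solves the equation in (1) if and only if
\begin{equation}\label{eq:h}
h'=(\cL+V(s))h,\qquad \cL h:=Dh+\tfrac12\dv(zh),
\end{equation}
where $V(s)=V_{\exp(-s/2)}$. The equation in (2) becomes \eqref{eq:h} with $V(s)=V_0$.

\smallskip
\emph{Step 1: The operator $\cL$.} Let $\beta_0=1/(8\max_i\nu_i)$ and $\psi=e^{\beta_0|z|^2}h$. Define Hilbert spaces by $\|h\|_\cH=\|\psi\|_{L^2}$ and $\|h\|_\cV^2=\|\psi\|_{H^1}^2+\|z\psi\|_{L^2}^2$, so that $\cV\subset\cH\subset\cV^*$ with compact embeddings. The operator $\cL:\cV\to\cV^*$ is bounded, and for each component
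\[
-\lb\cL h,h\rb_\cH=\sum_p\Big(\nu_{i_p}\|\nabla_{z_p}\psi\|_{L^2}^2+(\beta_0-4\nu_{i_p}\beta_0^2)\|z_p\psi\|_{L^2}^2\Big)-\frac{Nd}4\|\psi\|_{L^2}^2 .
\]
Thus $\cL$ satisfies G\aa rding's inequality, generates an analytic semigroup, and has compact resolvent.

The integral over $\R^{Nd}$ is continuous on $\cV^*$, and $\int\cL h=0$, $\cL G=0$, $\int G=I$. An eigenfunction of mean zero has a first non-vanishing moment, of some order $n\geq1$. Testing with the corresponding monomial shows that the eigenvalue is $-n/2$. On functions of mean zero the spectrum therefore lies in $(-\infty,-\frac12]$. On this subspace $\cL:\cV\to\cV^*$ is invertible, and for $0\leq\mu\leq\frac14$ the solutions of $h'=\cL h+S$ satisfy the maximal regularity estimate
\begin{equation}\label{eq:MR}
\|e^{\mu s}h\|_{L^\infty(0,s_1;\cH)\cap L^2(0,s_1;\cV)}\lesssim\|h(0)\|_\cH+\|e^{\mu s}S\|_{L^2(0,s_1;\cV^*)},
\end{equation}
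uniformly in $s_1$. Since $d\geq3$, Hardy's inequality gives $\|U^{1/2}h\|_\cH\lesssim\|h\|_\cV$. Consequently,
\begin{equation}\label{eq:hardy}
\|V(s)\|_{\cV\to\cV^*}+\|V'(s)\|_{\cV\to\cV^*}\lesssim\kappa,\qquad\|(1+U)h\|_{L^1}\lesssim\|h\|_\cV .
\end{equation}

\emph{Step 2: The invariant subspace.} Consider the map
\[
\Phi\mapsto G+\cL^{-1}\Big(\Phi\int V_0\Phi-V_0\Phi\Big)
\]
on the matrix-valued functions with $\int\Phi=I$ and $\|\Phi-G\|_\cV\leq1$. By \eqref{eq:hardy} it is a contraction for small $\kappa$. With $B:=\int V_0\Phi$, its fixed point satisfies
\begin{equation}\label{eq:Phi}
(\cL+V_0)\Phi=\Phi B,\qquad|B|+\|\Phi-G\|_\cV\lesssim\kappa .
\end{equation}

We need slightly more integrability of $\Phi$ near the diagonals. For $\mu\leq\frac1{16}$ and $L<\infty$, the weight $\omega=(1+U\wedge L)^{2\mu}$ is bounded and Lipschitz, and $|\nabla\omega|\lesssim\mu U^{1/2}\omega$. By Hardy's inequality,
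\[
|\lb\cL(\omega\Phi),\omega\Phi\rb_\cH-\lb\cL\Phi,\omega^2\Phi\rb_\cH|\lesssim\mu\|\omega\Phi\|_\cV^2 .
\]
Testing \eqref{eq:Phi} with $\omega^2\Phi$ thus gives
\[
\|\omega\Phi\|_\cV^2\lesssim\|\omega\Phi\|_\cH^2+(\mu+\kappa)\|\omega\Phi\|_\cV^2 .
\]
Here $\|\omega\Phi\|_\cH\lesssim\|\Phi\|_\cV$. Fix $\mu>0$ so small that the last term can be absorbed when $\kappa$ is small. Applying Hardy's inequality once more and letting $L\to\infty$, we find $\|U^{\frac12+2\mu}\Phi\|_\cH\lesssim1$. By \eqref{eq:Vbounds}, $|V_\eta-V_0|\lesssim\kappa\eta^{4\mu}U^{1+2\mu}$. Hence, for both choices of $V(s)$,
\begin{equation}\label{eq:rate}
\|(V(s)-V_0)\Phi\|_{\cV^*}\lesssim\kappa e^{-2\mu s},\qquad s\geq0 .
\end{equation}
We decrease $\kappa_0$ so that $|B|\leq\mu/4\leq\frac1{64}$.

\smallskip
\emph{Step 3: Asymptotics.} We consider two solutions of \eqref{eq:h}. If $V(s)=V_{\exp(-s/2)}$, then $|V(s)|\lesssim\kappa e^s$. Picard iteration for
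\[
h(s)=G+\int_{-\infty}^se^{(s-s')\cL}V(s')h(s')\,\dd s'
\]
gives a solution with $\|h(s)-G\|_\cV\lesssim\kappa e^s$ for $s\leq1$. We extend it to all $s$ and call it $h^\varrho$. If $V(s)=V_0$, we take $h^*(s)=e^{s(\cL+V_0)}G$, which lies in $C([0,\infty);\cV)$.

Let $h$ be either of them. For $s\geq0$ write $h=\Phi e^{sB}\xi+h^\circ$, with a matrix $\xi(s)$ and $\int h^\circ=0$. By \eqref{eq:Phi},
\[
\xi'=e^{-sB}\int S,\qquad(h^\circ)'=\cL h^\circ+S-\Phi\int S,\qquad S:=V(s)h^\circ+(V(s)-V_0)\Phi e^{sB}\xi .
\]
Let $X$ be the sum of $\sup_{[0,s_1]}|\xi|$ and the left-hand side of \eqref{eq:MR} for $h^\circ$. From \eqref{eq:hardy} and \eqref{eq:rate} we get $\|e^{\mu s}S\|_{L^2(0,s_1;\cV^*)}\lesssim\kappa X$. Hence $X\lesssim1+\kappa X$, and so $X\lesssim1$ uniformly in $s_1$.

It follows that $\xi(s)$ has a limit $Z$, and that $|\xi(s)-Z|\lesssim\kappa e^{-3\mu s/4}$. In particular $Z=I+O(\kappa)$ is invertible, and
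\begin{equation}\label{eq:asym}
\|h(s)Z^{-1}e^{-sB}-\Phi\|_\cH\lesssim e^{-\mu s/4},\qquad\sup_{s\geq0}\|h(s)Z^{-1}e^{-sB}\|_\cV\lesssim1 .
\end{equation}
For $s\geq1$ the second bound follows from the first and the smoothing estimate $\|h(s)\|_\cV\lesssim\|h(s-1)\|_\cH$. The latter holds for all solutions of \eqref{eq:h}, because the operators $\cL+V(s):\cV\to\cV^*$ are Lipschitz in $s$ and satisfy a uniform G\aa rding inequality; see \cite[Section 5.4]{Tan}.

\smallskip
\emph{Step 4: The kernels.} Let $Z_*$ and $Z'$ be the limits $Z$ belonging to $h^*$ and $h^\varrho$, respectively. Define
\begin{gather*}
\fa=2Z_*^{-1}BZ_*,\qquad Z_\varrho=(Z')^{-1}Z_*,\\
K^\e_\theta=h^\varrho\big(\log\tfrac\theta{\e^2}\big)_{[\theta]}Z_\varrho\e^\fa,\qquad
\wt K^r_\theta=h^*\big(\log\tfrac{\theta+r^2}{r^2}\big)_{[\theta+r^2]}\,r^\fa,
\end{gather*}
and define $K^0$ by (3). Then (1)--(3) hold.

With $s=\log(\theta/\e^2)$ we have $Z_\varrho\e^\fa=(Z')^{-1}e^{-sB}Z_*\theta^{\fa/2}$, and $r^\fa$ factorizes in the same way. So \eqref{eq:asym} gives the convergence in (4) in the norm of $L^1$. Together with \eqref{eq:hardy} it also gives, for each of the kernels,
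\[
\|K_\theta\|_{L^1}+\theta\|UK_\theta\|_{L^1}\lesssim_T\theta^{-1/64}.
\]
For $\theta\leq\e^2$ we use here $\|h^\varrho(s)\|_\cV\lesssim1$ and $|\e^\fa|\lesssim\theta^{-1/64}$ instead of \eqref{eq:asym}. Now \eqref{eq:Kbound} follows from Duhamel's formula
\[
K_\theta=e^{\theta D/2}K_{\theta/2}+\int_{\theta/2}^\theta e^{(\theta-\vartheta)D}V_\e K_\vartheta\,\dd\vartheta
\]
(with $V_0$ for $\wt K^r$) and from $\|e^{\vartheta D}\|_{L^1\to B^\alpha_{1,\infty}}\lesssim_T\vartheta^{-\alpha/2}$. Interpolation upgrades the convergence from $L^1$ to $B^\alpha_{1,\infty}$.

\smallskip
\emph{Step 5: Algebraic properties.} The construction commutes with simultaneous permutations of the $z_p$ and the tensor factors, so the three matrices preserve $\cP$. The potentials annihilate the basis tensors with at most one index different from $\ell+1$. On affine functions we therefore have $\fa=0$ and $Z_\varrho=Z_*=I$.

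Next, $\fa=2\int V_0G+O(\kappa^2)$. The integral of $|z_p-z_{p'}|^{-2}$ against a diagonal entry of $G$ is $1/(2(d-2)(\nu_{i_p}+\nu_{i_{p'}}))$. This gives \eqref{eq:expansion}.

If $g$ is diagonal, then all matrices above are diagonal, and the entries of $Z_\varrho$ and $Z_*$ are $1+O(\kappa)>0$. Consider the index $(i,i',\ell+1,\dots,\ell+1)$, and let $a$ be the number \eqref{eq:pair}, so that
\[
(\nu_i+\nu_{i'})\,a(d-2-a)=\sum_j\gamma_i^j\gamma_{i'}^j .
\]
Then $|z_1-z_2|^{-a}$ times the corresponding entry of $G$ is an eigenfunction of $\cL+V_0$ with eigenvalue $a/2$. After normalization it is close to that entry in $\cV$ when $\kappa$ is small. By the uniqueness in Step 2, the corresponding entry of $\fa$ is $a$.
\end{proof}

\subsection{A Tanaka formula and proof of Theorem \ref{t:products}}
For a kernel $\Psi$ and vector-valued $w_1,\dots,w_N$ on $\T^d$, define a $\cP^*$-valued function by
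\[
\lb Q,\Psi[w_1,\dots,w_N](x)\rb=\int_{\R^{Nd}}\big\lb\Psi(z)Q,\ w_1(x+z_1)\otimes\dots\otimes w_N(x+z_N)\big\rb\,\dd z .
\]
We abbreviate $\Psi[v]=\Psi[v,\dots,v]$ and $\Psi[v;w]=\sum_p\Psi[v,\dots,w,\dots,v]$, with $w$ in position $p$.

If $\alpha_p>0$, $\alpha>\sum_p\alpha_p$ and $q\in[1,\infty]$, then this extends to distributions, and
\begin{equation}\label{eq:multi}
\|\Psi[w_1,\dots,w_N]\|_{B^{\alpha-\sum\alpha_p}_{q,\infty}}\lesssim\|\Psi\|_{B^\alpha_{1,\infty}}\|w_1\|_{B^{-\alpha_1}_{q,\infty}}\prod_{p\geq2}\|w_p\|_{-\alpha_p}.
\end{equation}
The same holds with the exponent $q$ in any other position. Indeed, $(\Delta_n\Psi)[w_1,\dots,w_N]$ only involves the frequencies $\lesssim2^n$ of the $w_p$. By Minkowski's inequality its $L^q$-norm is at most a constant times $2^{-n(\alpha-\sum\alpha_p)}$ times the right-hand side. Its spectrum lies in a ball of radius $\lesssim2^n$, so summation over $n$ gives \eqref{eq:multi}.

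Fix a smooth $\chi$, supported in $\{|z|<\frac18\}$ and equal to $1$ near $0$. For $K=K^\e$ put
\[
\Psi_\theta=\chi K_\theta,\qquad\Xi_\theta=[D,\chi]K_\theta+(V[k_\e]-V_\e)\chi K_\theta .
\]
Then $\Xi=(D+V[k_\e]-\partial_\theta)\Psi$. The functions $(V[k_\e]-V_\e)\chi$ are smooth, and converge with all derivatives as $\e\downarrow0$. Define
\begin{equation}\label{eq:I}
\begin{aligned}
\cI^\e(v,b)(t)=\Psi_t[u_0^\e]&+\int_0^t\big(\Xi_{t-s}[v(s)]+\Psi_{t-s}[v(s);b(s)]\big)\dd s\\
&+\sum_j\int_0^t\Psi_{t-s}\big[v(s);\Gamma^jv(s)\,\dd W^j_\e(s)\big].
\end{aligned}
\end{equation}
Let $\wt\cI^r$ be given by the same formulas with $K=\wt K^r$ and $\e=0$.

\begin{lemma}\label{l:I}
Let $v,v'$ be progressively measurable and bounded by $R$ in $\cC^{-3\delta}$. With constants depending on $R,T,u_0$, but not on $\e$,
\begin{equation}\label{eq:I1}
\|\cI^\e(v,b)\|_{\cY_{1/4}}\leq C+o_\Lambda\|b\|_{\cY_{5/4}} .
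\end{equation}
Suppose also that $\|b\|_{L^8(0,T;\cC^{-5/4})}\leq R$ a.s. Then
\begin{gather}
\|\cI^\e(v,b)-\cI^\e(v',b')\|_{\cY_{1/4}}\leq o_\Lambda\Big(\sup_{t\leq T}e^{-\Lambda t}\|v(t)-v'(t)\|_{L^m(\Omega;\cC^{-3\delta})}+\|b-b'\|_{\cY_{5/4}}\Big),\label{eq:I2}\\
\|\cI^0(v,b)(t)-\Psi_t[u_0]\|_{L^m(\Omega;\cC^{-1/4})}\leq Ct^{3/64}.\label{eq:I3}
\end{gather}
Moreover, $\cI^\e(v,b)$ and $\wt\cI^r(v,b)$ converge to $\cI^0(v,b)$ in $\cY_{1/4}$ as $\e,r\downarrow0$.
\end{lemma}

\begin{proof}
Recall that $3N\delta=\frac3{64}$. We use \eqref{eq:multi} with $\alpha=\frac18,\frac12,\frac32$, the bound $\|\Xi_\theta\|_{B^{1/2}_{1,\infty}}\lesssim\|K_\theta\|_{B^{3/2}_{1,\infty}}$, and \eqref{eq:Kbound}. This gives
\begin{equation}\label{eq:det}
\|\Psi_\theta[u_0^\e]\|_{L^\infty}\lesssim\theta^{-\frac5{64}},\qquad\|\Xi_\theta[v]\|_{L^\infty}\lesssim\theta^{-\frac{49}{64}},\qquad\|\Psi_\theta[v;b]\|_{L^\infty}\lesssim\theta^{-\frac{49}{64}}\|b\|_{-5/4}.
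\end{equation}

For the stochastic term, write $W^j_\e$ as the image of a cylindrical Wiener process on $L^2$ under the Fourier multiplier $J_\e$ with symbol $\hat\varrho(\e n)\hat k(n)^{1/2}$. Define $q\geq2$ by $d/q=1+6\delta$. Then $H^{(d-2)/2}\subset B^{6\delta}_{q,\infty}$. Hence the operators $J_\e:L^2\to B^{4\delta}_{q,\infty}$ are uniformly bounded and converge in norm to $J_0$.

Multiplication maps $\cC^{-3\delta}\times B^{4\delta}_{q,\infty}$ into $B^{-3\delta}_{q,\infty}$. We apply \eqref{eq:multi} with $\alpha=\frac78$, and then the Besov embedding, noting that $\frac78-\frac3{64}-\frac dq\geq-\frac7{32}$. We obtain
\begin{equation}\label{eq:stoch}
\big\|\Psi_\theta[v;(\Gamma^jv)J_\e\varphi]\big\|_{-7/32}\lesssim\theta^{-\frac{29}{64}}\|\varphi\|_{L^2}.
\end{equation}

Now let $O(s)$ be any progressively measurable family of operators $L^2\to B^{-7/32}_{\infty,\infty}$. Apply the Burkholder--Davis--Gundy inequality to each block of its stochastic integral at each point, and argue as for \eqref{eq:embed}. Since $\frac7{32}+\delta<\frac14$, the norm of the integral in $L^m(\Omega;\cC^{-1/4})$ is at most a constant times
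\[
\Big(\int\big\|\|O(s)\|\big\|_{L^m(\Omega)}^2\dd s\Big)^{1/2}.
\]

On $(0,T)$ we have $\theta^{-5/64}\in L^8$, $\theta^{-49/64}\in L^{8/7}$ and $\theta^{-29/64}\in L^2$. The last two norms become $o_\Lambda$ after multiplication by $e^{-\Lambda\theta}$. Thus \eqref{eq:I1} follows from Young's inequality and \eqref{eq:I3} from H\"older's inequality. Here and below we use Minkowski's inequality, with $m\geq8$, to take moments inside time integrals.

By multilinearity, the bounds \eqref{eq:det} and \eqref{eq:stoch} hold for differences in $v$ with an extra factor $\|v-v'\|_{-3\delta}$. The only new term in \eqref{eq:I2} is
\[
\int_0^t(t-s)^{-\frac{49}{64}}\|v-v'\|_{-3\delta}\|b\|_{-5/4}\,\dd s\leq R\Big(\int_0^t(t-s)^{-\frac78}\|v-v'\|_{-3\delta}^{8/7}\,\dd s\Big)^{7/8},
\]
which satisfies the required bound. The last assertion follows from the same estimates applied to differences of kernels, of $J_\e$ and of $u_0^\e$, by Proposition \ref{p:kernels}(4) and dominated convergence.
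\end{proof}

\begin{proposition}[Tanaka formula]\label{p:tanaka}
Let $u$ solve \eqref{eq:linear} with data $(u_0^\e,W_\e)$ on $[0,\tau]$, where $\tau\leq T$. Suppose that $\sup_{t\leq\tau}\|u(t)\|_{-3\delta}$ and $\|b\|_{L^8(0,\tau;\cC^{-5/4})}$ are bounded random variables, and extend $u$ and $b$ by zero. Let $Q\in\cP$.
\begin{enumerate}[\rm(1)]
\item If $\e>0$, then $Q^\e(u)=\lb Q,\cI^\e(u,b)\rb$ on $(0,\tau)$.
\item If $\e=0$, then the limit \eqref{eq:product} exists and $[Q](u)=\lb Q,\cI^0(u,b)\rb$ on $(0,\tau)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Smooth kernels.} Let $\Psi$ be any kernel which is $C^1$ in $\theta\in[0,T]$, and smooth and compactly supported in $z$. Put $\Xi=(D+V[k_\e]-\partial_\theta)\Psi$. We claim that, a.s.\ on $\{t\leq\tau\}$,
\begin{equation}\label{eq:ito}
\Psi_0[u(t)]=\text{the right-hand side of \eqref{eq:I} with }v=u .
\end{equation}
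By periodizing $\Psi$ and expanding it in a Fourier series, this reduces to It\^o's product rule for $N$ semimartingales $\lb u_{i_p},\varphi_p\rb$. Their covariations have the densities
\[
\sum_j\big\lb(\Gamma^ju)_{i_p}\otimes(\Gamma^ju)_{i_{p'}},\ k_\e(z_p-z_{p'})\varphi_p(z_p)\varphi_{p'}(z_{p'})\big\rb .
\]
This expression for the covariance form is clear for smooth $u$. It extends to $\cC^{-3\delta}$ by continuity, since $k\in B^1_{1,\infty}(\T^d)$. These terms add up to $(V[k_\e]\Psi)[u]$, which proves \eqref{eq:ito}.

\smallskip
\emph{Step 2: The case $\e>0$.} The kernel $K^\e$ is smooth for $\theta>0$. Apply \eqref{eq:ito} to $\chi K^\e_{\theta+\theta_0}$ and let $\theta_0\downarrow0$. Since $u(t)$ is continuous, the left-hand side paired with $Q$ converges to $Q^\e(u(t))$, by Proposition \ref{p:kernels}(1). The right-hand side converges by \eqref{eq:Kbound} and the estimates in the proof of Lemma \ref{l:I}.

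\smallskip
\emph{Step 3: The case $\e=0$.} For $\psi\in H^1$ supported in $\{|z|<\frac14\}$ we have
\begin{equation}\label{eq:multiplier}
\|V[k]\psi\|_{B^{1/2}_{1,\infty}}\lesssim\|\psi\|_{H^1}.
\end{equation}
To see this, split $k$ with a smooth cut-off at distance $\eta\leq1$ from $0$. By the Cauchy--Schwarz and Hardy inequalities, the inner part contributes $O(\eta^{1/2}\|\psi\|_{H^1})$ in $L^1$, and the outer part $O(\eta^{-1/2}\|\psi\|_{H^1})$ in $W^{1,1}$. Real interpolation gives \eqref{eq:multiplier}.

Let $\Psi=\chi\wt K^r\in C([0,T];H^1)$, and let $(\omega_n)$ be mollifiers on $\R^{Nd}$. Then
\[
(D+V[k]-\partial_\theta)(\omega_n*\Psi)=\omega_n*\Xi+V[k](\omega_n*\Psi)-\omega_n*(V[k]\Psi).
\]
By \eqref{eq:multiplier}, the difference of the last two terms tends to $0$ in $B^{1/4}_{1,\infty}$, uniformly in $\theta$. We can therefore pass to the limit in \eqref{eq:ito}, and obtain
\[
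(\chi G_{[r^2]}r^\fa)[u(t)]=\wt\cI^r(u,b)(t)\qquad\text{on }\{t\leq\tau\}.
\]
The kernel $(1-\chi)G_{[r^2]}r^\fa$ tends to $0$ in $W^{1,1}$ as $r\downarrow0$, and $\lb Q,(G_{[r^2]}r^\fa)[u]\rb=(r^\fa Q)(\bP_{r^2}u)$. Lemma \ref{l:I} now gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:products}]
Parts (1) and (2) are contained in Proposition \ref{p:kernels}. Part (3) follows from Proposition \ref{p:tanaka}(2), by stopping when the norm of $u$ or of $b$ reaches a large level.
\end{proof}

\subsection{Proofs of local well-posedness and convergence}

\begin{proof}[Proof of Theorems \ref{t:local} and \ref{t:conv}]
We treat the polynomials of $u$ as a separate $\cP^*$-valued unknown $\cN$, and set
\[
\mathfrak b(\cN)_i=\dv\lb F_i,\cN\rb+\lb f_i,\cN\rb .
\]
This is a bounded linear map from $\cC^{-1/4}$ to $\cC^{-5/4}$.

\smallskip
\emph{Step 1: A truncated system.} Let $R>\|u_0\|_{-3\delta}$ and $T=R$. Let $\pi_R$ be the radial retraction onto the ball of radius $R$ in $\cC^{-3\delta}$, which is $2$-Lipschitz. Let $\phi_R$ be $1$ on $[0,R]$, $0$ on $[2R,\infty)$, and affine in between. As in \cite{AV22}, we truncate by a running norm:
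\[
\Theta_R\cN(t)=\phi_R\big(\|\cN\|_{L^8(0,t;\cC^{-1/4})}\big)\cN(t).
\]
On each $L^8(0,t;\cC^{-1/4})$ this map is bounded by $2R$ and $3$-Lipschitz. For the Lipschitz bound, write the difference as $(\phi_R-\phi_R')\cN'+\phi_R(\cN-\cN')$, where $\cN'$ is the path whose norm reaches $2R$ later and $\phi_R'$ is its cut-off factor. The weight $e^{-8\Lambda t}$ is a mixture of indicator functions of intervals $(0,t')$, so $\Theta_R$ is also $3$-Lipschitz on $\cY_{1/4}$.

On $\cX_{2\delta}\times\cY_{1/4}$ define
\[
\cT^\e(u,\cN)=\big(\bP u_0^\e+\bP*b+\cS^\e u,\ \cI^\e(\pi_Ru,b)\big),\qquad b=\mathfrak b(\Theta_R\cN).
\]
By Lemma \ref{l:linear}, \eqref{eq:embed} and \eqref{eq:I2}, its Lipschitz constant is at most $\frac14+o_\Lambda$. Fix $\Lambda$ such that this is at most $\frac12$ for all $\e\geq0$. Let $(u^{\e,R},\cN^{\e,R})$ be the fixed point. Lemma \ref{l:linear}(4) applies to $u^{\e,R}$.

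Since $u^{0,R}\in\cX_\delta$, Lemmas \ref{l:linear}(1) and \ref{l:I} show that $(\cT^\e-\cT^0)(u^{0,R},\cN^{0,R})\to0$. Hence the fixed points converge in $\cX_{2\delta}\times\cY_{1/4}$. By interpolation with the uniform H\"older bound, $u^{\e,R}\to u^{0,R}$ in $C^{\delta/4}([0,R];L^m(\Omega;\cC^{-3\delta}))$. As $m\delta/4>1$, Kolmogorov's criterion yields
\begin{equation}\label{eq:conv}
(u^{\e,R},\cN^{\e,R})\to(u^{0,R},\cN^{0,R})\quad\text{in }L^m\big(\Omega;C([0,R];\cC^{-3\delta})\times L^8(0,R;\cC^{-1/4})\big).
\end{equation}

\emph{Step 2: Localization.} Let $\tau^\e_R$ be the first time $t$ at which one of the quantities $t$, $\|u^{\e,R}(t)\|_{-3\delta}$ and $\|\cN^{\e,R}\|_{L^8(0,t;\cC^{-1/4})}$ reaches $R$.

The map $\cT^\e$ is causal: for every stopping time $\tau$, the restriction of $\cT^\e(u,\cN)$ to $[0,\tau]$ depends only on the restriction of $(u,\cN)$. Moreover, $\one_{[0,\tau]}\cT^\e$ is again a contraction. So a pair in $\cX_{2\delta}\times\cY_{1/4}$ which solves the fixed point equation on $[0,\tau]$ agrees there with $(u^{\e,R},\cN^{\e,R})$.

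In particular, the fixed points for different $R$ are consistent, and $\tau_R^0$ is positive and strictly increasing in $R$. This defines $(u,\cN)$ on $[0,\sigma)$, where $\sigma=\sup_R\tau_R^0$. By Proposition \ref{p:tanaka}(2), $\lb Q,\cN\rb=[Q](u)$. Thus $(u,\sigma)$ is a local solution.

\smallskip
\emph{Step 3: Uniqueness.} Let $(v,\sigma')$ be a local solution with localizing times $\sigma_n'$, and define $\cN'$ by $\lb Q,\cN'\rb=[Q](v)$. Let $\tau$ be the minimum of $\sigma_n'$ and the analogue of $\tau^0_R$ for $(v,\cN')$. By Lemma \ref{l:linear}(4), $\one_{[0,\tau]}v\in\cX_{2\delta}$. By Proposition \ref{p:tanaka}(2), $(v,\cN')$ solves the fixed point equation on $[0,\tau]$.

Step 2 now gives $v=u^{0,R}$ and $\cN'=\cN^{0,R}$ on $[0,\tau]$, and hence $\tau\leq\tau_R^0$. Almost surely, $\tau=\sigma_n'$ for large $R$. This proves Theorem \ref{t:local}(1).

\smallskip
\emph{Step 4: The blow-up criterion.} Fix $L>\|u_0\|_{-3\delta}$. For $R>L$ let
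\[
\tau=\tau_R^0\wedge L\wedge\inf\{t<\sigma:\|u(t)\|_{-3\delta}\geq L\}.
\]
Apply \eqref{eq:I1} on $[0,L]$, with $v=\one_{[0,\tau]}u$ and $b=\one_{[0,\tau]}\mathfrak b(\cN)$. Choosing $\Lambda$ large, depending on $L$ but not on $R$, we get
\[
\E\|\cN\|^m_{L^8(0,\tau;\cC^{-1/4})}\leq C_L .
\]
On the event $\{\sigma<L,\ \sup_{t<\sigma}\|u(t)\|_{-3\delta}<L\}$ we have $\tau=\tau_R^0$, and the norm on the left equals $R$. The probability of this event is thus at most $C_LR^{-m}$ for every $R>L$. This proves Theorem \ref{t:local}(2).

\smallskip
\emph{Step 5: Non-triviality.} By Proposition \ref{p:kernels}(3) and \eqref{eq:I3}, on $\{t<\tau_R^0\}$ we have
\[
[t^{-\fa/2}Q](u)(t)=\big\lb Z_*Q,(\chi\Phi_{[t]})[u_0]\big\rb+\mathrm{Rem}(t),\qquad\|\mathrm{Rem}(t)\|_{L^m(\Omega;\cC^{-1/4})}\lesssim t^{1/32}.
\]
Since $\int\Phi=I$ and $u_0$ is continuous, the first term converges uniformly to $(Z_*Q)(u_0)$. This proves Theorem \ref{t:local}(3).

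\smallskip
\emph{Step 6: Convergence.} Let $\e>0$. Repeating Step 3 with Proposition \ref{p:tanaka}(1), we find
\[
u^\e=u^{\e,R}\quad\text{and}\quad Q^\e(u^\e)=\lb Q,\cN^{\e,R}\rb\qquad\text{on }[0,\sigma^\e\wedge\tau_R^\e).
\]
The paths of $u^{\e,R}$ are continuous on $[0,R]\times\T^d$, so $\sigma^\e>\tau_R^\e$.

Let $\tau<\sigma$ be bounded. Then $\P(\tau<\tau_R^0)\to1$ as $R\to\infty$. For fixed $R$, \eqref{eq:conv} at level $2R$ shows that $\P(\tau<\tau_R^0,\ \tau^\e_{2R}\leq\tau)\to0$ as $\e\downarrow0$. Theorem \ref{t:conv} now follows from \eqref{eq:conv}.
\end{proof}

\subsection{Proof of positivity and global well-posedness}\label{ss:global}
For diagonal $g$ and $\e>0$, divide $u^\e_i$ by the pointwise stochastic exponential of $\sum_j\gamma_i^jW_\e^j$. This turns \eqref{eq:approx} into a parabolic system whose coefficients are continuous in $t$ and smooth in $x$. The classical positivity and comparison principles therefore apply path by path.

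\begin{proof}[Proof of Theorem \ref{t:global}]
The renormalization does not change the signs of the coefficients of $f$, so $f^\e$ is quasi-positive. Hence $u^\e\geq0$, and Theorem \ref{t:conv} gives $u_i\geq0$ and $[y^\bn](u)\geq0$.

For global existence we adapt the deterministic argument in \cite[Section 3]{Pie} to our norms, which are monotone on non-negative measures. Affine terms are not renormalized, so \eqref{eq:triangular} yields
\[
\sum_{i'\leq i}A_{ii'}[f_{i'}](u)\leq C\Big(1+\sum_{i'\leq\ell}u_{i'}\Big).
\]
Write the equation for $\sum_{i'\leq i}A_{ii'}u_{i'}\geq u_i$ in mild form with respect to $\nu_i\Delta$. For $t<\sigma$ we obtain
\begin{equation}\label{eq:tri}
\begin{aligned}
0\leq u_i(t)\leq{}&\sum_{i'\leq i}A_{ii'}P_{\nu_it}u_{0,i'}+C\int_0^tP_{\nu_i(t-s)}\Big(1+\sum_{i'\leq\ell}u_{i'}\Big)\dd s\\
&+\sum_{i'<i}A_{ii'}(\nu_{i'}-\nu_i)\int_0^t\Delta P_{\nu_i(t-s)}u_{i'}\,\dd s+\sum_{i'\leq i}\sum_jA_{ii'}\gamma_{i'}^j\int_0^tP_{\nu_i(t-s)}(u_{i'}\,\dd W^j).
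\end{aligned}
\end{equation}
We have $\|\Delta P_\theta w(x)\|_{L^m(\Omega)}\lesssim(\theta\wedge1)^{-1-\alpha/2}\tn w_\alpha$. The operator in the third term is therefore bounded on $\cX_\delta$, uniformly in $\Lambda\geq1$.

Fix $T$, and let $X_i=\|\one_{[0,\tau_R^0]}u_i\|_{\cX_\delta}$, which is finite. By \eqref{eq:tri} and the proof of Lemma \ref{l:linear}(1),
\[
X_i\leq C+\frac C\Lambda\sum_{i'\leq\ell}X_{i'}+C\sum_{i'<i}X_{i'}+\frac14X_i ,
\]
with $C$ independent of $R$ and $\Lambda$. Induction on $i$ gives $\sum_iX_i\leq C'(1+\Lambda^{-1}\sum_iX_i)$. For large $\Lambda$ the $X_i$ are thus bounded uniformly in $R$.

By Lemma \ref{l:linear}(2) and Kolmogorov's criterion, the stochastic terms in \eqref{eq:tri}, with integrands cut off at $\tau_R^0$, are bounded in $L^m(\Omega;C([0,T];\cC^{-3\delta}))$ uniformly in $R$. We now treat them as data and repeat the induction pathwise, with the norm $\sup_{t\leq T\wedge\tau_R^0}e^{-\Lambda t}\|\cdot\|_{-3\delta}$. This gives
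\[
\sup_R\,\E\sup_{t\leq T\wedge\tau_R^0}\|u(t)\|_{-3\delta}^m<\infty .
\]
Theorem \ref{t:local}(2) shows that $\sigma\geq T$ a.s.
\end{proof}

\subsection{Proof of the sharpness results}

\begin{proof}[Proof of Proposition \ref{p:sharp}{\rm(1)}]
Integrating \eqref{eq:KPP} over $\T^d$ and taking expectations shows that $u^\e\geq0$ is bounded in $L^2(\Omega\times(0,T+1)\times\T^d)$. By positivity, it suffices to show that every weak limit point $u$ vanishes on $(0,T)$. Below, all norms are taken on $\Omega\times(0,T)\times\T^d$ unless stated otherwise.

For $\theta\leq1$ and progressively measurable $v$ put
\[
M^\e_\theta v(t,x)=\gamma\int_t^{t+\theta}P_{t+2\theta-s}\big(v(s)\,\dd W_\e(s)\big)(x).
\]
The reaction term is bounded in $L^1$, so the mild formulation gives
\[
\big\|M_\theta^\e u^\e-P_\theta u^\e(\cdot+\theta)+P_{2\theta}u^\e\big\|_{L^1}\leq C\theta .
\]
For fixed $\theta$, $M_\theta^\e\to M^0_\theta$ in operator norm on $L^2$, since $\|\varrho_\e*\varphi-\varphi\|_H\lesssim\e^{1/2}\|\varphi\|_{L^2(\T^d)}$. By weak lower semicontinuity the last display holds for $M_\theta^0$ and $u$. Hence $\|M^0_\theta u\|_{L^1}\to0$ as $\theta\downarrow0$.

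On the other hand, $|k|*p_\theta\lesssim\theta^{-1}$, and therefore $\|p_\theta(x-\cdot)\varphi\|_H^2\lesssim\theta^{-1}P_\theta(\varphi^2)(x)$. By It\^o's isometry and the continuity of translations in $L^2$,
\[
\|M_\theta^0u-uM^0_\theta1\|_{L^2}\to0 .
\]
The Gaussian variable $M_\theta^01(t,x)$ is independent of $u(t,x)$. Its variance $\gamma^2\int_\theta^{2\theta}\|p_s\|_H^2\,\dd s$ tends to $\frac{\gamma^2\log2}{4(d-2)}>0$. So $\|M^0_\theta u\|_{L^1}$ converges to a positive multiple of $\|u\|_{L^1}$, and $u=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sharp}{\rm(2)} and {\rm(3)}]
Put $\beta=2$ in case (2). By comparison, it suffices to consider the solution of $\dd Y=\Delta Y\,\dd t+\gamma Y\,\dd W_\e$ with $Y(0)=1$. Partition $\T^d$ into congruent cubes $\mathsf Q$ of side comparable to $\e$, and put
\[
\Sigma(t)=\sum_{\mathsf Q}\E\Big(\int_{\mathsf Q}Y(t)\Big)^{1/2}.
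\]
By linearity, independence of the increments of $W$, and subadditivity of the square root, $\Sigma(t+\e^2)\leq\rho\,\Sigma(t)$. Here $\rho$ is the supremum of the corresponding sum at time $\e^2$ over all solutions started from a probability measure on one cube.

By the Feynman--Kac formula, the mass of such a solution in $\mathsf Q$ is $\mathbf E[\mathcal E(X);X_{\e^2}\in\mathsf Q]$. Here $X$ is an independent diffusion with generator $\Delta$ and law $\mathbf P^X$, and $\mathcal E(X)$ is the stochastic exponential of $\Upsilon=\gamma\int_0^{\e^2}\dd W_\e(s,X_s)$. Let $\mathsf B$ be the ball of radius $L\e$ around the initial cube, and let $\mathsf A$ be the event that $X$ stays in $\mathsf B$.

By Jensen's inequality, the paths outside $\mathsf A$ contribute at most $\sum_{\mathsf Q}\mathbf P^X(\mathsf A^c,X_{\e^2}\in\mathsf Q)^{1/2}$ to $\rho$. By Gaussian tail bounds this is at most $\frac14$ for a large $L$ independent of $\e$.

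Let $\xi=\lb W(\e^2),\one_{\mathsf B}\rb/(\e\|\one_{\mathsf B}\|_H)$, a standard Gaussian variable. For small $\e$ we have $\|\one_{\mathsf B}\|_H\eqsim_L\e^{d-\beta/2}$, and $k*\varrho_\e*\one_{\mathsf B}\gtrsim_L\e^{d-\beta}$ on $\mathsf B$. For paths in $\mathsf A$, the covariance of $\xi$ and $\Upsilon$ is thus at least $c_L\gamma\e^{1-\beta/2}$. For $M=\mathbf E[\mathcal E(X);\mathsf A]$ we obtain
\[
\E M^{1/2}\leq(\E e^\xi)^{1/2}\big(\E Me^{-\xi}\big)^{1/2}\leq e^{1/2}\exp\big(-\tfrac12c_L\gamma\e^{1-\beta/2}\big).
\]
Only $O(L^d)$ cubes meet $\mathsf B$. Hence $\rho\leq\frac12$ for small $\e$, provided that $\beta>2$ or $\gamma$ is large. Since the square root of the total mass is a supermartingale,
\[
\E\|Y(t)\|_{L^1}^{1/2}\lesssim\e^{-d/2}\,2^{-\lfloor t/\e^2\rfloor}\to0 .\qedhere
\]
\end{proof}

\end{document}
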